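\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\mathbb{C}\mathrm{H}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ithead}[1]{\par\medskip\noindent\textit{#1}\enspace}

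\title[Isoperimetry in Damek--Ricci spaces]{The sharp quantitative
isoperimetric inequality in Damek--Ricci spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42, 49Q20; Secondary 53C30, 53C35}
\keywords{Gromov--Ros conjecture, Damek--Ricci spaces, harmonic manifolds,
quantitative isoperimetric inequality, stable constant mean curvature
hypersurface}

\begin{document}

\begin{abstract}
We prove that geodesic balls are the only isoperimetric regions in every
Damek--Ricci space.  This extends Kalaj's solution of the Gromov--Ros
conjecture from rank-one symmetric spaces to all simply connected noncompact
homogeneous harmonic manifolds.  We also prove the inequality in sharp
quantitative form: for every finite-perimeter set, the isoperimetric deficit
controls the squared $L^2$ oscillation of the normal and the squared distance
from a ball, with a constant independent of the volume.  This estimate is new
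even in complex hyperbolic space.  The first result rests on a trace identity
that uses only harmonicity and the Riccati equation.  The second uses radial
deformations that carry all concentric spheres to spheres.  Finally, every
closed connected immersed stable constant mean curvature hypersurface in a
Damek--Ricci space is a geodesic sphere.
\end{abstract}

\maketitle

\section{Introduction}

The Gromov--Ros conjecture, recently proved by Kalaj \cite{Kalaj}, identifies
the isoperimetric regions of a noncompact rank-one symmetric space with its
geodesic balls.  The question makes sense in a wider class.  A necessary
condition for all balls to be isoperimetric is that all geodesic spheres have
constant mean curvature, that is, that the manifold be \emph{harmonic}.
Damek and Ricci \cite{DR} found infinitely many harmonic manifolds that are
not symmetric, the smallest of dimension seven.

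We recall their construction.  Let $\mathfrak v\oplus\mathfrak z$ be an algebra
of Heisenberg type.  Thus the sum is orthogonal, $\mathfrak z$ is central,
$[\mathfrak v,\mathfrak v]\subset\mathfrak z$, and the maps $J_Z$ on
$\mathfrak v$ defined by $\langle J_ZX,Y\rangle=\langle Z,[X,Y]\rangle$ satisfy
$J_Z^2=-|Z|^2$.  Adjoin an orthogonal unit vector acting as $\frac12$ on
$\mathfrak v$ and as $1$ on $\mathfrak z$.  The resulting simply connected
group $M$, with its left-invariant metric, is a \emph{Damek--Ricci space}.  We
multiply this metric by $\frac14$ and put
\[
 p=\dim\mathfrak v\ge1,\qquad q=\dim\mathfrak z,\qquad n=p+q+1.
\]
Throughout the paper $n\ge4$, which is automatic if $q\ge1$.  We admit $q=0$,
which gives real hyperbolic space.  The complex and quaternionic hyperbolic
spaces and the Cayley hyperbolic plane occur among the cases $q=1,3,7$.

\ithead{Main theorems.}
Write $|E|$ for volume and $B_\rho(o)$ for a geodesic ball.

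\begin{theorem}[Isoperimetric classification]\label{thm:iso}
Let $M$ be a Damek--Ricci space, and let $E\subset M$ be a finite-perimeter set
with $|E|=|B_\rho|$, where $0<\rho<\infty$.  Then
\[
 \Per(E)\ge\Per(B_\rho).
\]
Equality holds exactly when $E$ differs from a geodesic ball by a null set.
\end{theorem}

By a theorem of Heber \cite{Heber}, a simply connected homogeneous harmonic
manifold is, up to scale, Euclidean, rank-one symmetric, or Damek--Ricci.
Together with the classical constant-curvature cases, Theorem~\ref{thm:iso}
therefore covers all the noncompact ones.  Nonhomogeneous simply connected
harmonic manifolds, of which no example is known, are not treated here.

Our second theorem adds a remainder term.  Let $\partial^*E$ be the reduced
boundary, $\nu$ its outer normal, and $r_o=d(o,\cdot)$.

\begin{theorem}[Sharp stability, uniformly in the volume]\label{thm:quant}
For every Damek--Ricci space $M$ there is a constant $C=C(M)$ with the
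following property.  For every $\rho>0$ and every finite-perimeter set $E$ with
$|E|=|B_\rho|$, there is a point $o\in M$ such that
\begin{equation}\label{eq:quant}
 \int_{\partial^*E}|\nu-\nabla r_o|^2\,dA
 +\frac{|E\triangle B_\rho(o)|^2}{\sinh^2\!\rho\;\Per(B_\rho)}
 \le C\bigl(\Per(E)-\Per(B_\rho)\bigr).
\end{equation}
Any volume median of $E$ can serve as $o$.
\end{theorem}

In the second term, both the exponent and the dependence of the weight on
$\rho$ are optimal; see Remark~\ref{rem:optimal}.  We do not compute $C$.

The proof in \cite{Kalaj} uses symmetry twice.  The metric is diagonal in polar
coordinates, so that the trace of a second variation can be computed as an
explicit polynomial.  Also, the isotropy group is transitive on spheres.  In a
nonsymmetric Damek--Ricci space the Jacobi operator varies along a generic
geodesic, and the isotropy group is not transitive on spheres.  We show that
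the trace has the required sign as soon as
\[
 hU-3U^2-R\ge0,
\]
where $U$ is the shape operator of a geodesic sphere, $h$ is its trace, and $R$
is the radial Jacobi operator.  For $q\ge2$ this follows from Hessian
comparison alone.

For Theorem~\ref{thm:quant} we construct a second family of deformations with
the same trace, which maps every ball centered at $o$ onto a ball of equal
radius.  Along this family the Taylor remainder of the deficit is bounded by
the oscillation of the normal, and can be absorbed.  The argument uses no
selection principle and no regularity theory for almost minimizers.

\ithead{A smooth consequence.}
The sign of the trace also classifies stable critical points.

\begin{theorem}\label{thm:cmc}
Let $\Sigma$ be a closed connected two-sided immersed hypersurface of constant
mean curvature in a Damek--Ricci space.  If $\Sigma$ is stable under
volume-preserving variations, then it is a geodesic sphere.
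\end{theorem}

\ithead{Relation with previous work.}
For symmetric $M$, Theorem~\ref{thm:iso} is \cite[Theorem~1.1]{Kalaj}.  For
boundaries of domains in $\CH^m$, Theorem~\ref{thm:cmc} is contained in
\cite[Theorem~1.3]{Kalaj}.  We take from that paper the basic variational
scheme: center at a volume median, stretch the volume coordinate along rays,
and sum the second variations over the coordinate directions.  A similar
summation was used by Frank and Lieb \cite{FL} on the Heisenberg group, and by
Q.~Yang \cite{QYang} to find the sharp Folland--Stein constant on groups of
Heisenberg type.  See Z.~Yang \cite{ZYang} for extremals and stability in that
problem.  The recent Cartan--Hadamard comparison theorems
\cite{CGW,OpenAI,ADNR} do not imply Theorem~\ref{thm:iso}.  Nonsymmetric
Damek--Ricci spaces have planes of zero curvature \cite{Dotti}, so comparison
gives only the Euclidean profile there.

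In Euclidean space, sharp stability is due to Fusco, Maggi, and Pratelli
\cite{FMP}.  The strong form involving the normal is due to Fusco and Julin
\cite{FJ}, and \eqref{eq:deficit} below is the analogue of their decomposition
of the oscillation.  Hensel and Laux \cite{HL} give a Euclidean proof by
calibrations.  B\"ogelein, Duzaar, and Scheven \cite{BDS} treated real
hyperbolic space, with a constant depending on an upper bound for the radius.
In the other noncompact rank-one spaces, Silini \cite{Silini} proved stability
for $C^1$-small perturbations of spheres of bounded radius.

\ithead{Organization.}
Section~\ref{sec:framework} derives the trace identity and its sign.
Sections~\ref{sec:rigidity}, \ref{sec:stability}, and \ref{sec:cmc} prove
Theorems~\ref{thm:iso}, \ref{thm:quant}, and \ref{thm:cmc}, respectively.
Unless stated otherwise, $c$ and $C$ are positive constants depending only on
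$M$, and $f\asymp g$ means $cg\le f\le Cg$.

\section{The harmonic framework}\label{sec:framework}

\subsection{Polar geometry and the volume coordinate}

We use the following known facts; see \cite{DR} and
\cite[Chapters~3 and~4]{BTV}.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item $M$ is a homogeneous Hadamard manifold with sectional curvature in
$[-4,0]$.
\item About every point, the polar volume density is
$\Theta(r)=\sinh^{n-1}r\,\cosh^qr$.
\item If $q=0$ or $q=1$, then $M$ is real or complex hyperbolic space, and the
Jacobi operator has eigenvalues $-1$ and $-4$ with multiplicities $p$ and $q$.
If $q\ge2$, then $p\ge4$.
\end{enumerate}

Fix $o\in M$.  Let $r=r_o$, $N=\nabla r$, and $S_r=\partial B_r(o)$.  Let
$\theta=(\theta_1,\dots,\theta_n)$ be the direction map from $M\setminus\{o\}$
to the unit sphere $\Sph\subset T_oM$, written in an orthonormal basis
$e_1,\dots,e_n$.  Let $\sigma$ be the uniform probability measure on $\Sph$.
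By (D2), the mean curvature of $S_r$ is
\[
 h(r)=\Theta'/\Theta=p\coth r+2q\coth2r.
\]
It decreases to $Q=p+2q$, and $2<Q<2n$.  Put
\[
 v=|B_r|,\qquad I(v)=\Per(B_r),\qquad \phi(r)=\frac{v}{I(v)},\qquad
 \hat r=\min\{r,1\}.
\]
In the coordinates $(v,\theta)$ the volume form is $dv\,d\sigma$.  Primes on
$I$ refer to $v$, and primes on $h$ and $\phi$ refer to $r$.  We have $I'=h$ and
$I''=h'/I<0$.  The function $|I''|$ is decreasing, and
\begin{equation}\label{eq:Ipp}
 |I''(v)|\asymp\frac1{I(v)\sinh^2r}\asymp
 \begin{cases}
 v^{-1-1/n},&v\le1,\\
 v^{-1-2/Q},&v\ge1.
 \end{cases}
\end{equation}
On $N^\perp$ put $U=\nabla^2r$ and $R=\operatorname{Rm}(\cdot,N)N$, so that
$\nabla_NU+U^2+R=0$.

\begin{lemma}\label{lem:radial}
On $M\setminus\{o\}$ one has $\phi\asymp\hat r$ and
\begin{gather}
 \phi'+h\phi=1,\qquad 0<\phi'\le\phi/r\le1/n,\label{eq:phi}\\
 |d\theta|^2:=\sum_j|d\theta_j|^2=-h',\label{eq:dtheta}\\
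 1/r\le U\le2\coth2r,\qquad c\le\phi U\le\tfrac12.\label{eq:U}
\end{gather}
\end{lemma}

\begin{proof}
The relations $\phi\asymp\hat r$ and $\phi'+h\phi=1$ follow from the definition.
Strict concavity of $I$ gives $h\phi=vI'/I<1$.  Since $rh(r)$ is increasing,
$\phi(r)/r=\int_0^1\Theta(tr)/\Theta(r)\,dt$ decreases from the value $1/n$.
This gives \eqref{eq:phi}.

Identity \eqref{eq:dtheta} is a standard consequence of harmonicity.  Regard
the distance $d(z,x)$ as a function of both points, and apply $\frac12\Delta_z$
to $|\nabla_xd|^2=1$.  At $z=o$ we have $\partial_{z_j}d=-\theta_j$ and
$\Delta_zd=h(d)$.  Hence
\[
 0=\sum_j|\nabla\theta_j|^2+\langle\nabla r,\nabla h(r)\rangle
 =|d\theta|^2+h'.
\]

The first part of \eqref{eq:U} is Hessian comparison.  If $q\ge1$, then
\begin{equation}\label{eq:hlarge}
 h\ge(p/2+q)\,2\coth2r\ge4\coth2r.
\end{equation}
If $q=0$, then $U=h/(n-1)$.  In both cases $\phi U\le h\phi/2\le\frac12$.

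It remains to prove $U\ge c$.  This also follows from the positivity of
Busemann Hessians \cite{IKPS}, but a direct argument is short.  Suppose it
fails.  By homogeneity there are a point $x_0$, centers $o_k$, and unit vectors
$\xi_k\perp\nabla r_{o_k}$ at $x_0$ with $\nabla^2r_{o_k}(\xi_k,\xi_k)\to0$.
Then $r_k=d(x_0,o_k)\to\infty$.  Along the geodesic from $x_0$ to $o_k$, let
$Y_k$ be the Jacobi field with $Y_k(0)=\xi_k$ and $Y_k(r_k)=0$.  Its initial
data are bounded, and the index form and (D1) give
\[
 \int_0^{r_k}|Y_k'|^2\le\nabla^2r_{o_k}(\xi_k,\xi_k)\longrightarrow0.
\]
A subsequence converges to a parallel unit normal Jacobi field $Y$ along a ray
from $x_0$.  Then $tY(t)$ is also a Jacobi field, and in polar coordinates about
$x_0$ we have $d\theta(tY(t))=Y(0)$.  By \eqref{eq:dtheta},
$1\le t^2|h'(t)|$ for all $t>0$, which is false.
\end{proof}

\subsection{The harmonic trace identity}

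For $a\in T_oM$ with $|a|<1$, consider the following linear version of the
stretches of \cite{Kalaj}:
\[
 F_a(v,\theta)=\bigl((1+\langle a,\theta\rangle)v,\ \theta\bigr).
\]
Its volume Jacobian is $1+\langle a,\theta\rangle$.  For a unit vector $\nu$ at
a point $x\ne o$, let $J(a)=|\cof DF_a\,\nu|$ be the area Jacobian on
$\nu^\perp$, and define
\[
 \mathscr T(x,\nu)=\Delta_aJ(a)\big|_{a=0}.
\]
Write
\[
 \nu=\alpha N+\xi,\qquad \xi=\sqrt s\,e,\qquad s=1-\alpha^2,\qquad
 \mu=\langle Ue,e\rangle,
\]
where $e\perp N$ is a unit vector, and set $W=hU-3U^2-R$.

\begin{theorem}[Harmonic trace identity]\label{thm:trace}
One has
\begin{equation}\label{eq:trace}
 -\mathscr T=s\Bigl[\phi^2\langle We,e\rangle+2\phi\phi'\mu+\phi^2\mu^2
 -\alpha^2(\phi\mu-\phi')^2+\alpha^2\phi^2|d\theta(e)|^2\Bigr].
\end{equation}
For small $|a|$ the map $F_a$ is bi-Lipschitz, and $J$ and its first two
$a$-derivatives are bounded uniformly in $(x,\nu)$.
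\end{theorem}

\begin{proof}
Using the metric at $x=(v,\theta)$, identify $\xi$ and $e$ with covectors on
$\Sph$ at $\theta$.  Let $|\cdot|_w$ be the norm induced on such covectors by
the metric at $(w,\theta)$.  Put
\[
 b_1(\tau)=\frac{I(\tau v)}{I(v)},\qquad b_2(\tau)=\tau|e|_{\tau v},\qquad
 k=\sqrt{\alpha^2b_1^2+sb_2^2}.
\]

Take $a=te_j$, and put $\tau=1+t\theta_j$ and $\tilde v=\tau v$.  The covector
dual to $\nu$ is $\alpha\,dv/I(v)+\xi$, and
$\tau\,dv=d\tilde v-tv\,d\theta_j$.  Since
$\cof DF_a=\tau(DF_a)^{-\mathsf T}$, the function $J_j(t)=J(te_j)$ satisfies
\begin{equation}\label{eq:J}
\begin{aligned}
 J_j(t)^2&=\alpha^2b_1(\tau)^2+|\tau\xi-t\alpha\phi\,d\theta_j|_{\tau v}^2\\
 &=k(\tau)^2-2t\tau\alpha\phi\langle\xi,d\theta_j\rangle_{\tau v}
 +t^2\alpha^2\phi^2|d\theta_j|_{\tau v}^2.
\end{aligned}
\end{equation}
We sum over $j$, using $\sum\theta_j^2=1$ and $\sum\theta_j\,d\theta_j=0$.  The
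$t^2$-coefficient of the middle term is a fixed linear function of
$\theta_j\,d\theta_j$, so its sum vanishes.  At $t=0$, $\tau=1$, we obtain
\[
 \tfrac12\sum_j(J_j^2)''=\tfrac12(k^2)''+\alpha^2\phi^2|d\theta|^2,\qquad
 \sum_j(J_j')^2=(k')^2+\alpha^2\phi^2|d\theta(\xi)|^2.
\]
Also $k''=\alpha^2b_1''+sb_2''+\alpha^2s(b_1'-b_2')^2$ there.  Thus
\begin{equation}\label{eq:pretrace}
 \mathscr T=\alpha^2\bigl(b_1''+\phi^2|d\theta|^2\bigr)
 +s\bigl[b_2''+\alpha^2(b_1'-b_2')^2-\alpha^2\phi^2|d\theta(e)|^2\bigr].
\end{equation}
At $\tau=1$ we have $b_1'=h\phi$ and $b_1''=\phi^2h'$.  Hence the first term of
\eqref{eq:pretrace} vanishes by \eqref{eq:dtheta}.

Along the ray, the vector $Z$ dual to the fixed covector $e$ satisfies
$\nabla_NZ=-UZ$.  The Riccati equation gives
\[
 \partial_r|Z|^2=-2\langle UZ,Z\rangle,\qquad
 \partial_r^2|Z|^2=6|UZ|^2+2\langle RZ,Z\rangle.
\]
At $x$, therefore, $\partial_r|Z|=-\mu$ and
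$\partial_r^2|Z|=\langle(3U^2+R)e,e\rangle-\mu^2$.  The radius of the point
$(\tau v,\theta)$ has first and second $\tau$-derivatives $\phi$ and $-h\phi^2$
at $\tau=1$.  Using $1=\phi'+h\phi$, we find $b_2'=1-\phi\mu$,
$b_1'-b_2'=\phi\mu-\phi'$, and
\[
\begin{aligned}
 b_2''&=-2\phi\mu+h\phi^2\mu
 +\phi^2\bigl(\langle(3U^2+R)e,e\rangle-\mu^2\bigr)\\
 &=-\phi^2\langle We,e\rangle-2\phi\phi'\mu-\phi^2\mu^2.
\end{aligned}
\]
Substitution in \eqref{eq:pretrace} proves \eqref{eq:trace}.

These computations apply at every point of the ray.  In particular,
\begin{equation}\label{eq:logb}
 1-\frac1n\le\frac{d\log b_1}{d\log\tau}\le1,\qquad
 0\le\frac{d\log b_2}{d\log\tau}\le1.
\end{equation}
The quantities $h\phi$, $\phi^2h'$, $\phi U$, and $\phi^2R$ are bounded on $M$.
So the first two derivatives of $b_1$ and $b_2$ are uniformly bounded on compact
$\tau$-intervals.  Polarization and $\phi|d\theta|\le C$ give the same control
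of the other terms in \eqref{eq:J}, in any direction $a$.  Thus $J$ has bounded
derivatives and is uniformly close to $1$ for small $a$.  Two-sided bounds on
the cofactor and the determinant then bound $DF_a$ and its inverse.
\end{proof}

\subsection{The sign of the trace}

In complex hyperbolic space, let $\xi_\cH$ be the horizontal part of $\xi$, that
is, its component in the $(-1)$-eigenspace of $R$.

\begin{proposition}\label{prop:sign}
In every Damek--Ricci space,
\begin{equation}\label{eq:sign}
 -\mathscr T\ge c\,(\phi's+s^2).
\end{equation}
Moreover, $-\mathscr T\ge cs$ if $M\ne\CH^2$, and
$-\mathscr T\ge c|\xi_\cH|^2$ if $M=\CH^2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:radial}, $0<\phi'\le\phi\mu$ and $\phi\mu\ge c$.  Hence
$(\phi\mu-\phi')^2\le\phi^2\mu^2$, and \eqref{eq:trace} gives
\[
 -\mathscr T\ge\phi^2\langle W\xi,\xi\rangle+c\,(\phi's+s^2).
\]
If $q\ge2$, then $p/2+q\ge4$, so $U\le h/4$ by \eqref{eq:U} and
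\eqref{eq:hlarge}.  Since $R\le0$, we get $W\ge hU/4\ge c$.

If $q\le1$, then $U$ equals $\coth r$ and $2\coth2r$ on the eigenspaces of $R$
for $-1$ and $-4$.  The corresponding eigenvalues of $W$ are
\[
 (n-4)\coth^2r+q+1
 \qquad\text{and}\qquad
 (n-4)(\coth^2r+1)+\frac2{\cosh^2r},
\]
the second being present only for $q=1$.  Both are positive, and both are at
least $1$ except for the second one when $n=4$.  All the assertions follow,
because $\phi^2+\phi'\ge c$.
\end{proof}

\section{Finite-perimeter rigidity}\label{sec:rigidity}

We use the standard transformation, slicing, and Gauss--Green formulas for
finite-perimeter sets \cite{AFP,Maggi}.  Our maps and vector fields are smooth
off $o$.  The maps are bi-Lipschitz.  The fields are bounded and have integrable
divergence on the finite-volume sets considered.  Thus cutting off near $o$ and
near infinity produces no extra terms.

\subsection{Excess and radial slices}

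Let $E$ have finite perimeter and volume $V=|B_\rho|$.  For an arbitrary center
$o$, put $B=B_\rho(o)$, $H=h(\rho)$, $\delta=\Per(E)-I(V)$, and
\[
 \cE=\int_{\partial^*E}(1-\alpha),\qquad
 \cS=\int_{\partial^*E}s,\qquad
 \cT=-\int_{\partial^*E}\mathscr T,\qquad
 \cA=\int_{E\triangle B}|h-H|.
\]
Note that $|\nu-N|^2=2(1-\alpha)$ and $\cS\le2\cE$.  Since $\diver N=h$ and
$|E|=|B|$, we have $\cE=\Per(E)-\int_Eh$ and $\cA=I(V)-\int_Eh$.  Therefore
\begin{equation}\label{eq:deficit}
 \delta=\cE-\cA.
\end{equation}
On $B$ we have $h-H\ge|I''(V)|(V-v)$.  Integrating over $B\setminus E$, whose
volume is $|E\triangle B|/2$, gives
\begin{equation}\label{eq:bathtub}
 \cA\ge\tfrac18|I''(V)|\,|E\triangle B|^2.
\end{equation}

The trace vanishes at $\nu=-N$ as well as at $\nu=N$, so inward-facing boundary
needs separate attention.  For almost every $\theta$, the slice
$E_\theta=\{v:(v,\theta)\in E\}$ has finite measure $m(\theta)$ and is a locally
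finite union of intervals in $(0,\infty)$.  Its positive left endpoints have
$\alpha<0$.  The Jacobian of $\theta:\partial^*E\to(\Sph,\sigma)$ is
$|\alpha|/I(v)$.  Hence the sum of $I$ over all endpoints is integrable in
$\theta$, and almost every nonempty slice has an outermost interval
$(l(\theta),u(\theta))$.  Put $l=u=0$ for empty slices.  The area formula gives
\begin{equation}\label{eq:endpoints}
 \int_\Sph I(l)\,d\sigma\le\int_{\partial^*E\cap\{\alpha<0\}}|\alpha|
 \le\tfrac12\cE,\qquad
 \int_\Sph I(u)\,d\sigma\le\Per(E).
\end{equation}

For $w>0$ put
\[
 m_w(\theta)=|E_\theta\cap(0,w)|,\qquad \beta_w=|E\cap\{v>w\}|.
\]
Variances and norms of functions on $\Sph$ are taken with respect to $\sigma$.

\begin{lemma}\label{lem:jensen}
For every $w>0$,
\[
 \cA\le\tfrac12\cE+C|I''(V)|\bigl(\Var m_w+V\beta_w\bigr).
\]
\end{lemma}

\begin{proof}
Since $u\ge m$, we have $\int_{E_\theta}I'\ge I(u)-I(l)\ge I(m)-I(l)$.  Put
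$\Psi(z)=I(V)+H(z-V)-I(z)$.  The mean of $m$ is $V$, so \eqref{eq:endpoints}
yields
\[
 \cA\le\tfrac12\cE+\int_\Sph\Psi(m)\,d\sigma.
\]
By \eqref{eq:Ipp}, $\Psi'\le\int_V^\infty|I''|\le CV|I''(V)|$.  Also
\begin{equation}\label{eq:Psi}
 0\le\Psi(z)\le C|I''(V)|(z-V)^2\qquad(z\ge0).
\end{equation}
For $z\ge V/2$ this is Taylor's formula.  For $z\le V/2$ it follows from
$\Psi(z)\le\Psi(0)=\int_0^Vv|I''|\,dv\le CV^2|I''(V)|$, where we use $Q>2$.
Consequently
\[
 \Psi(m)\le C|I''(V)|\bigl((m_w-V)^2+V(m-m_w)\bigr).
\]
Integrate, noting that $\int(m_w-V)^2\,d\sigma=\Var m_w+\beta_w^2$ and
$\beta_w\le V$.
\end{proof}

A vector field $Y$ on $\Sph$ defines, in the coordinates $(v,\theta)$, a field on
$M\setminus\{o\}$ tangent to the spheres.  Its divergence is $\diver_\Sph Y$.  We
write $|Y|_\Sph$ for the round norm, and use it in $\|Y\|_2$ and $\|Y\|_\infty$.

\begin{lemma}\label{lem:annulus}
Let $0\le w_0<w_1$, and put
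\[
 \widehat m(\theta)=|E_\theta\cap(w_0,w_1)|,\qquad
 \Sigma'=\partial^*E\cap\{w_0<v<w_1\},\qquad
 \cE'=\int_{\Sigma'}(1-\alpha).
\]
If $Y$ is smooth and $|\langle Y,\nu\rangle|\le\kappa|Y|_\Sph$ on $\Sigma'$ for
a function $\kappa\ge0$, then
\[
 \Bigl(\int_\Sph\widehat m\,\diver_\Sph Y\,d\sigma\Bigr)^2
 \le\Bigl(\int_{\Sigma'}\kappa^2\Bigr)
 \bigl(\|Y\|_\infty^2\,\cE'+I(w_1)\|Y\|_2^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $E'=(E\cap\{v<w_1\})\cup\{v<w_0\}$.  Its reduced boundary consists of
$\Sigma'$ and of portions of centered spheres on which the normal is $N$.
Gauss--Green gives
$\int\widehat m\,\diver_\Sph Y\,d\sigma=\int_{\Sigma'}\langle Y,\nu\rangle$.
Applied to the field $|Y|_\Sph^2N$, it gives
\[
 \int_{\Sigma'}|Y|_\Sph^2
 \le\|Y\|_\infty^2\cE'+\int_{\partial^*E'}|Y|_\Sph^2\,\alpha
 =\|Y\|_\infty^2\cE'+\int_{E'}h|Y|_\Sph^2.
\]
The last integral is at most $I(w_1)\|Y\|_2^2$.  Now use the Cauchy--Schwarz
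inequality.
\end{proof}

\subsection{An estimate for bounded volumes}

\begin{proposition}\label{prop:bounded}
Suppose $V\le V_0$ and $\Per(E)\le2I(V)$.  Then, with $C=C(M,V_0)$,
\begin{align}
 \Per(E;\{r\ge3\rho\})&\le C(\cE+\cA),\label{eq:farper}\\
 \cA&\le\tfrac12\cE+C\sqrt{\cS(\cE+\cA)}.\label{eq:bounded}
\end{align}
\end{proposition}

\begin{proof}
In this proof constants may depend on $V_0$.  We have
\[
 V\asymp\rho^n,\qquad I(V)\asymp\rho^{n-1},\qquad
 H\asymp H-h(2\rho)\asymp\rho^{-1},\qquad |I''(V)|\asymp(\rho V)^{-1}.
\]
Let $\eta(r)$ increase from $0$ at $2\rho$ to $1$ at $3\rho$, with
$\eta'\le2/\rho$.  Then
\[
 \int_{\partial^*E}\eta\le\cE+\int_E(\eta'+h\eta)
 \le\cE+\frac C\rho|E\setminus B_{2\rho}(o)|\le\cE+C\cA,
\]
which proves \eqref{eq:farper}.

\ithead{The distant volume.}
Let $r\ge\rho$, and let $D_t(y)$ denote intrinsic balls in $S_r$.  Take the
point at distance $\rho$ beyond $y$ on the ray through $y$.  The ambient ball of
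radius $\rho$ about this point lies between $S_r$ and $S_{r+2\rho}$.  Radial
projection onto $S_r$ from outside does not increase lengths, so it maps that
ball into $D_\rho(y)$.  Hence $V\le2\rho e^{2\rho H}\Area(D_\rho(y))$, and
$\Area(D_\rho(y))\ge cI(V)$.

If $L\ge3$ and $r\ge L\rho$, the antipode of $y$ is at distance at least $2L\rho$
from $y$.  Placing centers along a minimizing geodesic of $S_r$, we find at
least $(L-1)/2$ disjoint intrinsic $\rho$-balls in $D_{L\rho}(y)$.  Fix
$L=L(M,V_0)$ so large that $\Area(D_{L\rho}(y))\ge4I(V)$ for all such $r$ and
$y$.

By \eqref{eq:endpoints}, $\Area(E\cap S_r)\le\Per(E)\le2I(V)$ for almost every
$r$.  So $E\cap S_r$ fills at most half of each ball $D=D_{L\rho}(y)$.  The Gauss
equation and $U\ge0$ show that $S_r$ has sectional curvature at least $-4$.
Under this bound, Buser's inequality states that on any intrinsic ball of
radius $t$,
\[
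 \int|f-\bar f|\le e^{C_n(1+t)}\,t\int|\nabla f|,
\]
where $\bar f$ is the mean over the ball; see \cite{Buser} and
\cite[Section~5.6]{SaloffCoste}.  Therefore
$\Area(E\cap D)\le C\rho\Per_{S_r}(E\cap S_r;D)$.  By Bishop--Gromov comparison,
$S_r$ has a cover by such balls with bounded overlap.  Sum over this cover,
integrate over $r\ge L\rho$, and use the coarea formula on $\partial^*E$.  With
$w=|B_{L\rho}|$, this and \eqref{eq:farper} give
\begin{equation}\label{eq:beta}
 \beta_w\le C\rho\int_{\partial^*E\cap\{r\ge L\rho\}}\sqrt s
 \le C\rho\sqrt{\cS(\cE+\cA)}.
\end{equation}

\ithead{The variance.}
For a smooth function $\chi$ of mean zero on $\Sph$, solve
$\Delta_\Sph\psi=\chi$ and put $Y=\nabla_\Sph\psi$.  Then
$\|Y\|_\infty\le C\|\chi\|_\infty$ and $\|Y\|_2\le\|\chi\|_2$.  By Rauch
comparison, Lemma~\ref{lem:annulus} applies on $(0,w)$ with
$\kappa=C\rho\sqrt s$.  Let $\chi$ tend in $L^2$ to $m_w$ minus its mean, keeping
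$|\chi|\le w\le CV$.  We obtain
\[
 (\Var m_w)^2\le C\rho^2\cS\bigl(V^2\cE+I(V)\Var m_w\bigr).
\]
Since $\rho I(V)\asymp V$ and $\cS\le2\cE$, it follows that
$\Var m_w\le C\rho V\sqrt{\cS\cE}$.  Inserting this and \eqref{eq:beta} in
Lemma~\ref{lem:jensen} proves \eqref{eq:bounded}.
\end{proof}

\subsection{Classification of minimizers}

Fix $z_0\in M$.  A \emph{volume median} of $E$ is a minimizer of
\[
 \Phi(z)=\int_E\bigl(d(z,x)-d(z_0,x)\bigr)\,dx.
\]
One exists even if $E$ is unbounded.  Indeed, if $B_t(z_0)$ contains three
quarters of the volume of $E$, then
$\Phi(z)\ge\frac12Vd(z,z_0)-2tV$.  Differentiation under the integral shows that
a median $o$ satisfies
\begin{equation}\label{eq:balance}
 \int_E\theta\,dx=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
A complete noncompact manifold with cocompact isometry group has an
isoperimetric region of every positive volume \cite[Theorem~4.25]{Ritore}.  Let
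$E$ be any such region in $M$, so that $\delta\le0$, and let $o$ be a median of
$E$.  By \eqref{eq:balance}, $|F_aE|=V$.  Hence
\[
 a\longmapsto\Per(F_aE)=\int_{\partial^*E}J(a)
\]
has a minimum at $0$.  The bounds in Theorem~\ref{thm:trace} allow us to take
its Laplacian under the integral, and we get $\cT\le0$.  By \eqref{eq:sign},
$\cS=0$.  Then \eqref{eq:bounded} gives $\cE\ge2\cA$, and \eqref{eq:deficit}
gives $0\ge\delta\ge\cA$.  By \eqref{eq:bathtub}, $E=B$ up to a null set.

Thus every minimizer is a ball.  All balls of volume $V$ have perimeter $I(V)$,
so the inequality and its equality case follow.
\end{proof}

\section{Sharp stability at all volumes}\label{sec:stability}

We keep the notation of Section~\ref{sec:rigidity}.  Theorem~\ref{thm:iso} and
\eqref{eq:deficit} now give, for every set and every center,
\begin{equation}\label{eq:AleE}
 \cA\le\cE.
\end{equation}
We first bound $\cE$ by $\delta$ and $\cT$.  We then bound $\cT$ by $\delta$ and
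a small multiple of $\cE$.

\subsection{Coercivity of the integrated trace}

\begin{proposition}\label{prop:coercive}
If $\Per(E)\le2I(V)$, then for every center
\[
 \cE\le4\delta+C\cT,
\]
with $C$ independent of $V$.
\end{proposition}

\begin{proof}
By \eqref{eq:deficit} it suffices to show
\begin{equation}\label{eq:goal}
 \cA\le\tfrac34\cE+C\cT.
\end{equation}
The first two cases prove this for $V\ge V_0$, with a suitable $V_0=V_0(M)$.

\ithead{Case 1: large volumes, $M\ne\CH^2$.}
For $0<\lambda<1$, let $E^\lambda$ be the image of $E$ under
$(v,\theta)\mapsto(\lambda v,\theta)$.  The area Jacobian of this map is the
function $k(\lambda)$ from the proof of Theorem~\ref{thm:trace}.  The new unit
normal has radial component $\alpha b_1/k$.  By \eqref{eq:logb},
\[
 \lambda\le b_1\le\lambda^{1-1/n},\qquad\lambda\le b_2\le1.
\]
In particular the map is bi-Lipschitz, and
$k-|\alpha|b_1\le sb_2^2/k\le s/\lambda$.  Since
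$|\alpha|-\alpha\le1-\alpha$, we get
\[
 \cE(E^\lambda)=\int_{\partial^*E}(k-\alpha b_1)
 \le\lambda^{1-1/n}\cE+\lambda^{-1}\cS.
\]

Put $v_0=1/\lambda$ and assume $V>v_0$.  Split
$\cA=\cA_{\rm in}+\cA_{\rm out}$ according to whether $v<v_0$ or $v\ge v_0$.  For
$v\ge v_0$, integration of \eqref{eq:Ipp} gives
\[
 |I'(\lambda v)-I'(\lambda V)|\ge c\lambda^{-2/Q}|I'(v)-I'(V)|,
\]
with $c$ independent of $\lambda$.  Thus
$\cA(E^\lambda)\ge c\lambda^{1-2/Q}\cA_{\rm out}$.  Applying \eqref{eq:AleE} to
$E^\lambda$ yields
\[
 \cA_{\rm out}\le C\lambda^{2/Q-1/n}\cE+C\lambda^{-2}\cS.
\]
Because $Q<2n$, we can fix $\lambda=\lambda(M)$ so that the first term is at
most $\cE/8$.

If $u(\theta)\ge v_0$, then $(0,v_0)\setminus E_\theta\subset(0,l(\theta)]$.
Hence \eqref{eq:endpoints} gives
\[
 \cA_{\rm in}\le\tfrac12\cE+I(v_0)\,\sigma\{u<v_0\}.
\]
A slice with $u<v_0$ misses $(v_0,V)$, so
\[
 \sigma\{u<v_0\}\int_{v_0}^V\bigl(I'(v)-I'(V)\bigr)\,dv\le\cA\le\cE.
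\]
By \eqref{eq:Ipp}, the integral is at least $cV^{1-2/Q}$ when $V\ge2v_0$.  For
large $V$ we therefore have $\cA_{\rm in}\le\frac58\cE$.  Since $\cS\le C\cT$ by
Proposition~\ref{prop:sign}, \eqref{eq:goal} follows.

\ithead{Case 2: large volumes, $M=\CH^2$.}
Here the trace controls only $|\xi_\cH|^2$ uniformly, and we use the
sub-Laplacian $\Delta_\cH=\diver_\Sph\nabla_\cH$ of $\Sph=\Sph^3$.  We need three
classical facts \cite{FS,SanchezCalle}.  Balls of small radius $t$ in the
Carnot--Carath\'eodory distance $d_{\rm cc}$ have measure $\asymp t^4$.
Functions of mean zero satisfy $\|\psi\|_4\le C\|\nabla_\cH\psi\|_2$.  The
horizontal gradient of the Green kernel is bounded by $Cd_{\rm cc}^{-3}$.

Let $\chi$ be smooth, solve $\Delta_\cH\psi=\chi-\int\chi\,d\sigma$, and put
$Y=\nabla_\cH\psi$.  Then
\[
 \|Y\|_2\le C\|\chi\|_{4/3},\qquad
 \|Y\|_\infty\le C\|\chi\|_1^{1/4}\|\chi\|_\infty^{3/4}.
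\]
The first bound follows by testing the equation with $\psi$.  The second follows
by splitting the Green integral at distance
$(\|\chi\|_1/\|\chi\|_\infty)^{1/4}$.  The ambient length of $Y$ is
$|Y|_\Sph\sinh r$, and $v$ is a constant multiple of $\sinh^4r$.  We may thus
take $\kappa=Cw_1^{1/4}|\xi_\cH|$ in Lemma~\ref{lem:annulus}.  For $w_1\ge1$ and
$\cT'=-\int_{\Sigma'}\mathscr T$, the result is
\begin{equation}\label{eq:CR}
 \Bigl(\int_\Sph\Bigl(\widehat m-\int_\Sph\widehat m\,d\sigma\Bigr)
 \chi\,d\sigma\Bigr)^2
 \le Cw_1^{1/2}\,\cT'\Bigl(\|\chi\|_1^{1/2}\|\chi\|_\infty^{3/2}\,\cE'
 +w_1\|\chi\|_{4/3}^2\Bigr).
\end{equation}
By approximation this holds for all bounded measurable $\chi$.

Let $V\ge1$ and $w=4V$.  Apply \eqref{eq:CR} on $(0,w)$, with $\chi$ equal to
$m_w$ minus its mean.  This gives
$(\Var m_w)^2\le CV^{1/2}\cT(V^2\cE+V\Var m_w)$, and so
\begin{equation}\label{eq:CRvar}
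 \Var m_w\le C\bigl(V^{3/2}\cT+V\cE\bigr).
\end{equation}

For $i\ge1$ put
\[
 v_i=2^iV,\qquad A_i=\{\theta:(v_i,v_{i+1})\subset E_\theta\},\qquad
 z_i=v_i\,\sigma(A_i)\le V.
\]
Apply \eqref{eq:CR} on $(v_i,v_{i+1})$ with $\chi=\mathbf 1_{A_i}$, and write
$\cE_i,\cT_i$ for $\cE',\cT'$.  On $A_i$ we have $\widehat m=v_i$, whereas the
mean of $\widehat m$ is at most $V\le v_i/2$.  Hence
\[
 z_i^2\le C\cT_i\,z_i^{1/2}(\cE_i+z_i).
\]
So either $z_i\le\cE_i$ or $z_i^{1/2}\le C\cT_i$.  In both cases
$z_i\le\cE_i+CV^{1/2}\cT_i$.

If $u(\theta)>w$, choose $i\ge1$ with $v_{i+1}<u\le v_{i+2}=4v_i$.  Either
$\theta\in A_i$, or $l>v_i$.  In the second case $u\le4l\le I(l)$, because
$I'\ge4$.  Using \eqref{eq:endpoints}, we conclude that
\[
 \beta_w\le\int_{\{u>w\}}u\,d\sigma\le4\sum_iz_i+\tfrac12\cE
 \le C\bigl(\cE+V^{1/2}\cT\bigr).
\]
Since $|I''(V)|\asymp V^{-3/2}$, this estimate, \eqref{eq:CRvar}, and
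Lemma~\ref{lem:jensen} give
\[
 \cA\le\bigl(\tfrac12+CV^{-1/2}\bigr)\cE+C\cT.
\]
This implies \eqref{eq:goal} for large $V$.

\ithead{Case 3: $V\le V_0$.}
On $\{r\le3\rho\}$ the function $\phi'$ is bounded below by a positive constant.
Use the first term of \eqref{eq:sign} there.  On the complement use the second
term, together with \eqref{eq:farper}, \eqref{eq:AleE}, and Cauchy--Schwarz.
We obtain $\cS\le C\cT+C\sqrt{\cT\cE}$.  By \eqref{eq:bounded} and
\eqref{eq:AleE}, $\cA\le\frac12\cE+C\sqrt{\cS\cE}$.  Two applications of Young's
inequality give \eqref{eq:goal}.
\end{proof}

\subsection{Stretches that preserve spheres}

The set $F_aB$ is a ball only to first order in $a$.  We now correct this
without changing the trace.

\begin{lemma}\label{lem:G}
There are $a_0=a_0(M)>0$ and bi-Lipschitz homeomorphisms $G_a$ of $M$,
$|a|\le a_0$, with $G_0=\mathrm{id}$ and $G_a(o)=o$, such that $G_a(x)$ is smooth
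in $(a,x)$ for $x\ne o$ and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G_a(B_r(o))=B_r\bigl(\exp_o(\phi(r)a)\bigr)$ for every $r>0$.
\item On $M\setminus\{o\}$, the metric satisfies $\frac12g\le G_a^*g\le2g$, and
the $a$-derivatives of $G_a^*g$ of order at most three are bounded by $C$.
\item Let $\omega_a=\det DG_a$.  At $a=0$,
\[
 \partial_{a_j}\omega_a=\theta_j,\qquad \Delta_a\omega_a=0,\qquad
 \Delta_a|\cof DG_a\,\nu|=\mathscr T.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $|a|\le1$, the ball on the right of (i) is strictly convex and contains $o$.
Each ray from $o$ meets its boundary exactly once.  Define
$G_a(\exp_or\theta)=\exp_o\varrho\theta$, where $\varrho>0$ solves
\begin{equation}\label{eq:varrho}
 d\bigl(\exp_o(\phi(r)a),\exp_o\varrho\theta\bigr)=r.
\end{equation}
The triangle inequality gives $|\varrho-r|\le\phi(r)|a|$.

To prove (ii), we first note that for every $i\ge1$,
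\begin{equation}\label{eq:symbol}
 |\phi^{(i)}|\le C_i\,\hat r^{\,1-i},\qquad
 |\nabla^id|\le C_i\min\{d,1\}^{1-i}
 \quad\text{off the diagonal of }M\times M.
\end{equation}
The first bound follows from smoothness of $\phi$ at $0$ and from
$\phi'=1-h\phi$.  For $d\le1$, the second follows from smoothness of $d^2$ and
homogeneity.  For $d\ge1$, it follows from interior Schauder estimates for the
equation $\Delta_{M\times M}d=2h(d)$.  Indeed, $d$ is Lipschitz, $h$ and all its
derivatives are bounded on $[\frac12,\infty)$, and $M\times M$ is homogeneous.

Fix $x_0\ne o$, and measure all lengths, including $\phi$, in units of
$\hat r(x_0)$.  In these units $r(x_0)\ge1$.  The curvature and its derivatives
are bounded independently of $x_0$, and the injectivity radius is infinite.  By
\eqref{eq:symbol} and $\phi\asymp\hat r$, the function
\[
 D(a,x,z)=d\bigl(\exp_o(\phi(r(x))a),\exp_x(zN)\bigr)-r(x)
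\]
has uniformly bounded derivatives of each order on a neighborhood of
$(0,x_0,0)$ of uniform size.  Here $x$ is written in normal coordinates at
$x_0$.  Moreover $D(0,x,z)=z$.  The implicit function theorem gives a solution
$z(a,x)$ of $D=0$ on a smaller neighborhood of uniform size, with uniform bounds
on its derivatives.  Thus $G_a(x)=\exp_x(z(a,x)N)$ has uniformly bounded
derivatives in $(a,x)$.  Assertion (ii) is invariant under scaling, so it holds
for small $a_0$.

Consequently $G_a$ is a local diffeomorphism off $o$ that preserves each ray.
Since $|\varrho-r|\le\phi|a|$, it is an increasing bijection of each ray.  This
proves (i), and (ii) then gives the bi-Lipschitz property.

For (iii), differentiate \eqref{eq:varrho} at $a=0$.  There the left side equals
$\varrho$, its $a_j$-derivative is $-\phi\theta_j$, and its $a$-Laplacian is
$\phi^2h(\varrho)$.  Since $\phi\theta_j$ does not depend on $\varrho$, we get
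\[
 \partial_{a_j}\varrho=\phi\theta_j,\qquad\Delta_a\varrho=-h\phi^2.
\]
For $\tilde v=|B_\varrho|$ this becomes $\partial_{a_j}\tilde v=v\theta_j$ and
$\Delta_a\tilde v=0$.  The function $\tilde v=(1+\langle a,\theta\rangle)v$
defining $F_a$ satisfies the same identities.  The volume and area Jacobians of
a map $(v,\theta)\mapsto(\tilde v,\theta)$ are smooth functions of
$(\tilde v,d\tilde v)$.  By the chain rule, their gradients and Laplacians at
$a=0$ agree for the two families.
\end{proof}

\begin{proposition}\label{prop:taylor}
There is $t_0=t_0(M)>0$ such that, if $o$ is a volume median of $E$, then
\[
 \cT\le\frac{2n}{t^2}\,\delta+Ct\,\cE\qquad(0<t\le t_0).
\]
\end{proposition}

\begin{proof}
Put
\[
 V_a=|G_aE|,\qquad f(a)=\Per(G_aE)-I(V)-H(V_a-V).
\]
By Lemma~\ref{lem:G}, $f(0)=\delta$ and $\Delta f(0)=-\cT$.  We claim that
\begin{equation}\label{eq:third}
 |\nabla^3f(a)|\le C\cE\qquad(|a|\le a_0).
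\end{equation}

Let $N_a$ be the outward unit normal field of the foliation $\{G_a(S_r)\}$.  Each
leaf is a geodesic sphere of radius $r$, so
\[
 (\diver N_a)\circ G_a=h(r).
\]
Let $\Gamma_a(X,Y)=\langle\cof DG_a\,X,\cof DG_a\,Y\rangle$, and define
\[
 \mathfrak e_a(\nu)=\sqrt{\Gamma_a(\nu,\nu)}
 -\frac{\Gamma_a(\nu,N)}{\sqrt{\Gamma_a(N,N)}}.
\]
Since $N_a\circ G_a$ is the normalization of $\cof DG_a\,N$, the Gauss--Green
formula for $N_a$ on $G_aE$ reads
\[
 \Per(G_aE)=\int_{\partial^*E}\mathfrak e_a(\nu)+\int_Eh\,\omega_a.
\]
The set $G_aB$ is a ball of radius $\rho$.  Hence $\int_B\omega_a=V$, and the
last formula applied to $B$ gives $\int_Bh\,\omega_a=I(V)$.  Subtracting, we
obtain the exact identity
\begin{equation}\label{eq:exact}
 f(a)=\int_{\partial^*E}\mathfrak e_a(\nu)
 -\int_{E\triangle B}|h-H|\,\omega_a.
\end{equation}
For every $a$, the function $\mathfrak e_a$ and its first $\nu$-derivatives
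vanish at $\nu=N$.  The same is then true of its $a$-derivatives.  Both
$\Gamma_a$ and $\omega_a$ are smooth functions of $G_a^*g$, so
Lemma~\ref{lem:G}(ii) gives
\[
 |\nabla_a^3\mathfrak e_a(\nu)|\le C|\nu-N|^2,\qquad
 |\nabla_a^2\omega_a|+|\nabla_a^3\omega_a|\le C.
\]
Now \eqref{eq:third} follows from \eqref{eq:exact} and \eqref{eq:AleE}.

Next, $V_a-V=\int(\mathbf 1_E-\mathbf 1_B)\,\omega_a$ vanishes at $a=0$.  By
\eqref{eq:balance}, so does its gradient.  Hence
$|V_a-V|\le C|a|^2|E\triangle B|$.  Apply Theorem~\ref{thm:iso} to $G_aE$, and
then use \eqref{eq:Psi}, \eqref{eq:bathtub}, and \eqref{eq:AleE}:
\[
 f(a)\ge-\Psi(V_a)\ge-C|a|^4|I''(V)|\,|E\triangle B|^2\ge-C|a|^4\cE.
\]
Average this over the $2n$ points $a=\pm te_j$.  Taylor's formula and
\eqref{eq:third} give
\[
 -Ct^4\cE\le\delta-\frac{t^2}{2n}\cT+Ct^3\cE,
\]
which is the assertion.
\end{proof}

\subsection{Conclusion and optimality}

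\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Let $o$ be a volume median of $E$.  If $\Per(E)>2I(V)$, then
$\cE\le\Per(E)\le2\delta$.  Otherwise, Propositions~\ref{prop:coercive} and
\ref{prop:taylor} give
\[
 \cE\le(4+Ct^{-2})\delta+Ct\,\cE.
\]
Choose $t=t(M)$ small enough to absorb the last term.  In either case
$\cE\le C\delta$.  The first term of \eqref{eq:quant} equals $2\cE$.  The second
is at most $C\cA\le C\cE$, by \eqref{eq:Ipp}, \eqref{eq:bathtub}, and
\eqref{eq:AleE}.
\end{proof}

\begin{remark}[Optimality]\label{rem:optimal}
Fix $V$ and let $E_t=\{v<V(1+t\theta_1\theta_2)\}$, a set of volume $V$.  On its
boundary $\alpha>0$ and $s\le Ct^2V^2|d\theta|^2/I(v)^2$.  Since
$\delta\le\cE\le\cS$ for this set, \eqref{eq:dtheta} gives, for small $t>0$,
\[
 \delta(E_t)\le Ct^2V^2|I''(V)|.
\]
A ball of volume $V$ centered at a nearby point $\exp_ob$ has the form
\[
 \{v<V+I(V)\langle b,\theta\rangle+O(|b|^2)\}.
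\]
The function $\theta_1\theta_2$ is not in the span of the $\theta_j$.  Hence
$\inf_z|E_t\triangle B_\rho(z)|\ge ctV$ for small $t$, with $c$ independent of
$V$.  So the exponent $2$ in the second term of \eqref{eq:quant} cannot be
lowered.  By \eqref{eq:Ipp}, the weight of that term is optimal for every
$\rho$, up to a factor depending only on $M$.
\end{remark}

\section{Rigidity of stable immersed hypersurfaces}\label{sec:cmc}

Let $\iota:\Sigma\to M$ be as in Theorem~\ref{thm:cmc}, with unit normal $\nu$
and constant mean curvature $H_\Sigma=\diver_\Sigma\nu$.  Stability means that
\[
 \mathcal Q(f)=\int_\Sigma
 \Bigl(|\nabla f|^2-\bigl(|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)\bigr)
 f^2\Bigr)\ge0
 \qquad\text{whenever }\int_\Sigma f=0.
\]
By density this holds for $f\in H^1(\Sigma)$.  For any smooth variation with
initial normal speed $f$, the second derivative of area minus $H_\Sigma$ times
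signed volume equals $\mathcal Q(f)$; see \cite{BCE}.

\begin{proof}[Proof of Theorem~\ref{thm:cmc}]
Since $\Sigma$ need not bound a domain, we first find a substitute for the
median.  For any center $o$, the field $X=\phi N$ is smooth on $M$.  By
Lemma~\ref{lem:radial}, $\nabla X$ is symmetric, has trace $1$, and has
eigenvalues in $(0,\frac12]$.  Therefore
\[
 H_\Sigma\int_\Sigma\phi\alpha=\int_\Sigma\diver_\Sigma X
 \ge\tfrac12\Area(\Sigma).
\]
Orient $\Sigma$ so that $H_\Sigma>0$.  Then $\int_\Sigma\phi\alpha$ has a
positive lower bound independent of $o$.  Consider the continuous vector field
\[
 Z(o)=\int_\Sigma\phi\,\alpha\,\theta\ \in T_oM,
\]
and fix $x_0\in M$.  As $o\to\infty$, angle comparison shows that
$|\theta(x)-\theta(x_0)|\to0$ uniformly for $x\in\iota(\Sigma)$.  Since $\phi$ is
bounded, $Z$ points inward along large spheres about $x_0$.  By Brouwer's
theorem it has a zero $o$.  For this center, the functions
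$f_j=\phi\alpha\theta_j$ have mean zero.  They are Lipschitz and $O(r)$, by
Lemma~\ref{lem:radial}.

Let $\eta_\varepsilon(r)$ be a cutoff equal to $0$ for $r\le\varepsilon$ and to
$1$ for $r\ge2\varepsilon$, with $0\le\eta_\varepsilon'\le2/\varepsilon$.  Deform
$\Sigma$ by the smooth maps
\[
 (v,\theta)\longmapsto\bigl((1+t\eta_\varepsilon\theta_j)v,\theta\bigr).
\]
The initial normal speed is $\eta_\varepsilon f_j$.  Signed volume is the
integral over the deformed hypersurface of the smooth form $v\,d\sigma$, which
is the contraction of the volume form with $X$.  It is therefore affine in $t$.
So $\mathcal Q(\eta_\varepsilon f_j)$ is the second derivative of area.

Outside $B_{2\varepsilon}(o)$, the area Jacobian is $J_j$.  Inside, the
computation of \eqref{eq:J} shows that its square is
\[
 \alpha^2b_1(\tau)^2+\bigl|(\tau+t\phi\eta_\varepsilon'\theta_j)\xi
 -t\alpha\phi\eta_\varepsilon\,d\theta_j\bigr|_{\tau v}^2,
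 \qquad\tau=1+t\eta_\varepsilon\theta_j.
\]
Since $\phi\eta_\varepsilon'\le C$, its first two derivatives at $t=0$ are
bounded independently of $\varepsilon$.  As $\varepsilon\to0$, the area of
$\iota^{-1}(B_{2\varepsilon}(o))$ tends to zero, and
$\eta_\varepsilon f_j\to f_j$ in $H^1(\Sigma)$.  Hence
\[
 0\le\sum_j\mathcal Q(f_j)=\int_\Sigma\mathscr T.
\]
By \eqref{eq:sign}, $s=0$ almost everywhere.  The Lipschitz function
$r\circ\iota$ then has zero gradient, so it is constant.  Thus $\iota$ is a
covering of a geodesic sphere.  That sphere is simply connected, and $\iota$ is
a diffeomorphism onto it.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADNR}
M.~Agnoletto, M.~F. Da Silva, S.~Nardulli, and R.~Resende,
\emph{The generalized Cartan--Hadamard conjecture}, arXiv:2610.37817.

\bibitem{AFP}
L.~Ambrosio, N.~Fusco, and D.~Pallara,
\emph{Functions of Bounded Variation and Free Discontinuity Problems},
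Oxford University Press, 2000.

\bibitem{BCE}
J.~L. Barbosa, M.~do Carmo, and J.~Eschenburg,
\emph{Stability of hypersurfaces of constant mean curvature in Riemannian
manifolds}, Math. Z. \textbf{197} (1988), 123--138.

\bibitem{BTV}
J.~Berndt, F.~Tricerri, and L.~Vanhecke,
\emph{Generalized Heisenberg Groups and Damek--Ricci Harmonic Spaces},
Lecture Notes in Math. 1598, Springer, 1995.

\bibitem{BDS}
V.~B\"ogelein, F.~Duzaar, and C.~Scheven,
\emph{A sharp quantitative isoperimetric inequality in hyperbolic $n$-space},
Calc. Var. Partial Differential Equations \textbf{54} (2015), 3967--4017.

\bibitem{Buser}
P.~Buser, \emph{A note on the isoperimetric constant},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 213--230.

\bibitem{CGW}
S.~Chen, M.~Ghomi, and P.~Wang,
\emph{The isoperimetric inequality and CMC hypersurfaces in Cartan--Hadamard
manifolds}, arXiv:2609.20517.

\bibitem{DR}
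E.~Damek and F.~Ricci,
\emph{A class of nonsymmetric harmonic Riemannian spaces},
Bull. Amer. Math. Soc. \textbf{27} (1992), 139--142.

\bibitem{Dotti}
I.~Dotti, \emph{On the curvature of certain extensions of $H$-type groups},
Proc. Amer. Math. Soc. \textbf{125} (1997), 573--578.

\bibitem{FS}
G.~B. Folland and E.~M. Stein,
\emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg
group}, Comm. Pure Appl. Math. \textbf{27} (1974), 429--522.

\bibitem{FL}
R.~L. Frank and E.~H. Lieb,
\emph{Sharp constants in several inequalities on the Heisenberg group},
Ann. of Math. (2) \textbf{176} (2012), 349--381.

\bibitem{FJ}
N.~Fusco and V.~Julin,
\emph{A strong form of the quantitative isoperimetric inequality},
Calc. Var. Partial Differential Equations \textbf{50} (2014), 925--937.

\bibitem{FMP}
N.~Fusco, F.~Maggi, and A.~Pratelli,
\emph{The sharp quantitative isoperimetric inequality},
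Ann. of Math. (2) \textbf{168} (2008), 941--980.

\bibitem{Heber}
J.~Heber, \emph{On harmonic and asymptotically harmonic homogeneous spaces},
Geom. Funct. Anal. \textbf{16} (2006), 869--890.

\bibitem{HL}
S.~Hensel and T.~Laux,
\emph{The quantitative isoperimetric inequality: A calibration argument},
arXiv:2606.17172.

\bibitem{IKPS}
M.~Itoh, S.~Kim, J.~Park, and H.~Satoh,
\emph{Hessian of Busemann functions and rank of Hadamard manifolds},
arXiv:1702.03646.

\bibitem{Kalaj}
D.~Kalaj,
\emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact
type}, arXiv:2607.20055.

\bibitem{Maggi}
F.~Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems},
Cambridge University Press, 2012.

\bibitem{OpenAI}
OpenAI, \emph{Generalized Cartan--Hadamard isoperimetry and Euclidean equality
rigidity}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{Ritore}
M.~Ritor\'e, \emph{Isoperimetric Inequalities in Riemannian Manifolds},
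Progress in Mathematics 348, Birkh\"auser, 2023.

\bibitem{SaloffCoste}
L.~Saloff-Coste, \emph{Aspects of Sobolev-Type Inequalities},
Cambridge University Press, 2002.

\bibitem{SanchezCalle}
A.~S\'anchez-Calle,
\emph{Fundamental solutions and geometry of the sum of squares of vector
fields}, Invent. Math. \textbf{78} (1984), 143--160.

\bibitem{Silini}
L.~Silini,
\emph{Quantitative $C^1$-stability of spheres in rank one symmetric spaces of
non-compact type}, arXiv:2304.02412.

\bibitem{QYang}
Q.~Yang,
\emph{The optimal constant in the $L^2$ Folland--Stein inequality on the H-type
group}, arXiv:2301.03332.

\bibitem{ZYang}
Z.~Yang,
\emph{Extremals and stability for the Folland--Stein inequality on H-type
groups}, arXiv:2609.30531.

\end{thebibliography}

\end{document}
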